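\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Negative derivations of Jacobian algebras.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Yau's conjecture that the Jacobian algebra of a weighted
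homogeneous isolated singularity has no non-zero derivation of negative
weight. Halperin's conjecture follows for every space whose rational
cohomology is such an algebra. The main step shows that a weighted
homogeneous polynomial of order at least three with an isolated critical
point still has a critical point after some of its variables are given
generic values.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background.}
A finite dimensional, positively graded algebra always has derivations of
weight $\geq 0$: the Euler derivation and its multiples. Derivations
which lower the weight are more elusive. Two long-standing conjectures,
one from topology and one from singularity theory, predict that in
important cases there are none.

The first is Halperin's \cite[\S 39]{FHT}. It concerns the degeneration of
Serre spectral sequences, and by a theorem of Meier \cite{Meier} it is
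equivalent to the statement that a graded Artinian complete intersection
over $\Q$ has no negative derivations. It is known for algebras on at most
three generators \cite{Lupton}, for the cohomology of equal rank
homogeneous spaces \cite{ST} and in formal dimension at most twenty
\cite{KW}. In general it is open (see \cite{Das} for a recent discussion).

The second is Yau's. A weighted homogeneous polynomial $f$ with an
isolated critical point has a finite dimensional Jacobian algebra (or
moduli algebra)
$$\Jac(f)=\C[x_1,\ldots,x_n]/(\partial_1f,\ldots,\partial_nf),$$
and the conjecture is that $\Jac(f)$ has no negative derivations. In other
words, the Yau Lie algebra $\mathrm{Der}(\Jac(f))$ is non-negatively
graded. The question arises in the programme of recognizing
quasi-homogeneous singularities from this Lie algebra \cite{XY}. It was
answered in three variables by Chen, Xu and Yau \cite{CXY} and in four
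variables by Chen \cite{Chen}. In more variables, the results known to us
restrict the weights. Yau and Zuo \cite{YZ} treat the case where the
smallest weight is at least half the largest, and Chen, Yau and Zuo
\cite{CYZ} treat algebras whose relations have sufficiently large weight.

\subsection{Contents.}
We prove Yau's conjecture in any number of variables, for all weights and
over any field of characteristic zero (Theorem \ref{thm:main}).

One step of the proof follows the work of Greenlees, Hess and Shamir on complete
intersections in rational homotopy theory \cite[Section 12]{GHS}. To show
that an even generator of top degree is a cocycle, they treat the earlier
generators as coefficients. A finiteness hypothesis supplies a monic
polynomial in the top generator, and differentiating that polynomial
finishes the argument because the characteristic is zero. We do the same
with the first variable moved by a derivation, taking the variables of
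smaller weight as coefficients.

The difficulty is to find the polynomial. Divide the variables into the
lighter ones $y$ and the rest $z$. The relations $\partial f/\partial z$
have the smallest weights, so a negative derivation preserves the ideal
they generate. However, their zero locus is usually not finite over
$y$-space. What we prove instead is that it \emph{dominates} $y$-space
(Theorem \ref{thm:dominance}). The $z$ are then algebraic over the field
$k(y)$, and this is enough. The proof of dominance combines a degree
argument with the classical fact that limits of differentials form an
isotropic variety. That fact underlies Hironaka's theorem on Thom's $a_f$
condition \cite{Hironaka} and the specialization of conormal varieties
\cite{Sabbah}. We include a proof of the case we need.

The method gives a little more than Yau's conjecture. It applies to the
quotient of $\Jac(f)$ by the Hessian, for which the corresponding
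conjecture was studied in few variables by Ma, Yau and Zuo \cite{MYZ}. It
also proves Halperin's conjecture for all spaces with Jacobian cohomology,
and for a generic complete intersection with the same weights as a
Jacobian algebra. It does not prove Halperin's conjecture in general, and
Example \ref{eg:notgradient} shows where the gradient structure is needed.

\subsection{The layout of the paper.}
Notation is fixed in Section \ref{sec:conventions}. In Section
\ref{sec:jacobian} we state the main theorem and dispose of the quadratic
terms of $f$. Section \ref{sec:criterion} gives a criterion for the absence
of negative derivations. The geometry needed to verify it occupies the
next two sections: Section \ref{sec:limits} deals with limits of
differentials, and Section \ref{sec:dominance} proves the dominance
theorem. The pieces are assembled in Section \ref{sec:proof}, and the
consequences for fibrations are drawn in Section \ref{sec:halperin}.
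Section \ref{sec:examples} tests the hypotheses on examples.

\section{Conventions.}
\label{sec:conventions}

\subsection{Terminology for graded algebras.}
Throughout, $k$ is a field of characteristic zero and
$P=k[x_1,\ldots,x_n]$. Each variable $x_i$ has a positive integer weight
$w_i$, and $\fm=(x_1,\ldots,x_n)$. We write $\partial_i$ for
$\partial/\partial x_i$.

A $k$-linear derivation $D$ of a graded algebra $A$ has {\em weight $-e$}
if $D(A_j)\subseteq A_{j-e}$ for all $j$. A {\em negative derivation} is a
non-zero derivation of weight $-e$ for some $e>0$.

\subsection{Grading conventions.}
Two measures of size will appear. The words {\em weight} and
{\em homogeneous} always refer to the grading defined by the $w_i$. The
word {\em order} refers to powers of $\fm$, so that $f$ has order at least
three when $f\in\fm^3$. In Section \ref{sec:halperin} the weight becomes
the cohomological degree.

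\subsection{Other conventions.}
A {\em splitting} is a partition of the variables into two lists
$y=(y_1,\ldots,y_m)$ and $z=(z_1,\ldots,z_r)$, either of which may be
empty. Given a splitting, we put
$$J(f)=(\partial_1f,\ldots,\partial_nf)\quad\mbox{ and }\quad
J_z(f)=(\partial f/\partial z_1,\ldots,\partial f/\partial z_r).$$

Varieties are complex and reduced. A differential form {\em vanishes on}
an irreducible variety if its restriction to the smooth locus is zero. It
suffices to check this on a non-empty open subset in the Euclidean
topology. If $W\lra V$ is a dominant map of irreducible varieties, generic
smoothness shows that a form vanishes on $V$ if and only if its pullback
vanishes on $W$.

\section{Jacobian algebras.}
\label{sec:jacobian}

\subsection{The conjecture.}

\begin{defn}
A homogeneous polynomial $f\in\fm^2$ is {\em isolated} if its
{\em Jacobian algebra} $\Jac(f)=P/J(f)$ is finite dimensional over $k$.
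\end{defn}

Over $\C$ this says that the origin is the only critical point of $f$. We
always write $d$ for the weight of $f$, so that $\partial_if$ has weight
$d-w_i$. Our aim is the following theorem.

\begin{thm}
\label{thm:main}
If $f$ is isolated, then $\Jac(f)$ has no negative derivations.
\end{thm}

The conjecture is usually stated with the normalization $2w_i\leq d$, but
we do not need to assume this. The proof is completed in Section
\ref{sec:proof}. We first record two standard facts.

\subsection{Removing the quadratic terms.}

\begin{lemma}
\label{lem:split}
If $f$ is isolated, there is an isolated polynomial $f'$ of order at least
three, in possibly fewer variables, such that $\Jac(f)\cong\Jac(f')$ as
graded algebras.
\end{lemma}

\begin{proof}
The quadratic part of $f$ is homogeneous, so its radical is a graded
subspace. After a homogeneous linear change of coordinates, the variables
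are $(u,v)$ and the quadratic part is a non-degenerate form in $u$ alone.
The homogeneous elements $\partial f/\partial u_a$ and $v_b$ then give a
basis of $\fm/\fm^2$, so they are polynomial generators of $P$. Hence the
natural map $k[v]\lra P/(\partial f/\partial u)$ is an isomorphism.

Let $\phi_a(v)$ correspond to $u_a$ under this isomorphism. It is
homogeneous of the same weight as $u_a$ and has order at least two. Put
$f'(v)=f(\phi(v),v)$, which is homogeneous and has order at least three.
Since $\partial f/\partial u$ vanishes at $(\phi(v),v)$, the chain rule
gives
$$\frac{\partial f'}{\partial v_b}(v)=
\frac{\partial f}{\partial v_b}(\phi(v),v).$$
Thus $\Jac(f)\cong k[v]/J(f')$.
\end{proof}

If no variables remain then $\Jac(f)=k$, which has no non-zero
derivations.

\subsection{The weights.}

\begin{lemma}
\label{lem:weights}
Suppose $f\in\fm^3$ is isolated. For each $i$ there are an index $l$ and
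an integer $a\geq 2$ with $d=aw_i+w_l$. In particular $2w_i<d$.
\end{lemma}

\begin{proof}
Some $\partial_lf$ has non-zero restriction to the $x_i$-axis, so it
contains a monomial $x_i^a$. We have $a\geq 2$ because
$\partial_lf\in\fm^2$, and comparing weights gives $d-w_l=aw_i$.
\end{proof}

\section{Derivations and algebraic elements.}
\label{sec:criterion}

This section contains the differentiation step modelled on
\cite[Proposition 12.2 and Lemma 12.3]{GHS}. It makes no reference to $f$.

\subsection{Differentiating a relation.}
The following well known observation is where the characteristic enters.

\begin{lemma}
\label{lem:monic}
Let $K$ be a field of characteristic zero, $B$ a non-zero commutative
$K$-algebra and $\delta$ a $K$-linear derivation of $B$. If $b\in B$ is
algebraic over $K$, then $\delta(b)$ is not a unit.
\end{lemma}

\begin{proof}
Let $\mu$ be the monic polynomial of least degree $N$ with $\mu(b)=0$.
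Since $B\neq 0$, we have $N\geq 1$. Applying $\delta$ gives
$\mu'(b)\delta(b)=0$. If $\delta(b)$ were a unit, $\mu'/N$ would be a monic
polynomial of smaller degree vanishing at $b$.
\end{proof}

\subsection{A criterion.}
Let $\fa$ be a homogeneous ideal of $P$, and let $\omega$ be the weight of
one of the variables. The {\em splitting at $\omega$} takes
$y=(y_1,\ldots,y_m)$ to be the variables of weight $<\omega$ and $z$ to be
those of weight $\geq\omega$.

\begin{defn}
\label{defn:adapted}
A homogeneous ideal $\fb\subseteq\fa$ is {\em adapted to $\omega$} if the
following hold for the splitting at $\omega$.
\begin{enumerate}
\item[(i)] For some $c$, the ideal $\fb$ is generated in weights $\leq c$
and contains all homogeneous elements of $\fa$ of weight $<c$.
\item[(ii)] $\dim P/\fb\leq m$.
\item[(iii)] $\fb\cap k[y]=0$.
\end{enumerate}
\end{defn}

\begin{prop}
\label{prop:criterion}
Suppose that for each weight $\omega$ of a variable, $\fa$ contains an
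ideal adapted to $\omega$. Then $P/\fa$ has no negative derivations.
\end{prop}

\begin{proof}
Suppose $D$ is a non-zero derivation of $P/\fa$ of weight $-e<0$. Lift it
to a derivation $\xi$ of $P$ by choosing $\xi(x_j)$ to be a representative
of $D(x_j)$ of weight $w_j-e$, taking $\xi(x_j)=0$ whenever $D(x_j)=0$.
Then $\xi(\fa)\subseteq\fa$.

Choose $x_i$ of least weight with $\xi(x_i)\neq 0$. Put $\omega=w_i$ and
use the splitting at $\omega$. By this choice, $\xi$ annihilates $k[y]$.
The element $h=\xi(x_i)$ has weight less than $\omega$, so it involves none
of the variables $z$. Thus
$$0\neq h\in k[y].$$

Let $\fb$ be adapted to $\omega$. The derivation $\xi$ takes each generator
of $\fb$ to an element of $\fa$ of weight $<c$, so $\xi(\fb)\subseteq\fb$
by (i). Accordingly, with $K=k(y)$, it induces a $K$-linear derivation
$\delta$ of
$$B=K\otimes_{k[y]}P/\fb.$$
By (iii), $B\neq 0$. A prime of $B$ corresponds to a prime
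$\fp\supseteq\fb$ with $\fp\cap k[y]=0$. By (ii), the domain $P/\fp$ has
transcendence degree at most $m$, so it is algebraic over $k[y]$. Hence the
finitely generated $K$-algebra $B$ has Krull dimension zero, and is
therefore finite dimensional over $K$.

In particular, $x_i$ is algebraic over $K$ in $B$. But $\delta(x_i)=h$ is a
non-zero element of $K$, contradicting Lemma \ref{lem:monic}.
\end{proof}

For a Jacobian ideal, the natural candidate for $\fb$ is $J_z(f)$.
Conditions (i) and (ii) will be immediate, and the next two sections are
devoted to (iii).

\section{Limits of differentials.}
\label{sec:limits}

In this section $k=\C$, and $f_0\in\C[z_1,\ldots,z_r]$ is an arbitrary
polynomial, possibly zero. Its critical locus
$$C=\{z\in\C^r \mid \dd f_0(z)=0\}$$
may have positive dimension. We show that the critical points of a generic
small perturbation of $f_0$ can approach only finitely many points of $C$.

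\subsection{The limit variety.}
Let $(z,p)$ be coordinates on the cotangent bundle $\C^r\times\C^r$, and
let $\alpha=\sum_jp_j\,\dd z_j$. Let $\Gamma$ be the Zariski closure of
$$\{(z,p,\eps)\in\C^r\times\C^r\times\C \mid \eps\neq 0,\ \eps p=\dd f_0(z)\}.$$
This is an irreducible variety on which $\eps$ is not identically zero and
on which $\eps p=\dd f_0(z)$. Define
$$\Lambda=\{(z,p)\mid (z,p,0)\in\Gamma\}\subseteq C\times\C^r.$$
If $z_\nu\to z$, $0\neq\eps_\nu\to 0$ and
$\dd f_0(z_\nu)/\eps_\nu\to p$, then $(z,p)\in\Lambda$.

The next lemma is classical \cite{Hironaka,Sabbah}.

\begin{lemma}
\label{lem:isotropic}
The form $\alpha$ vanishes on every irreducible subvariety $V$ of
$\Lambda$.
\end{lemma}

\begin{proof}
View $V$ as a proper subvariety of $\Gamma$, and let $\tilde\Gamma$ be the
normalization of the blow-up of $\Gamma$ along $V$. The preimage of $V$ has
pure codimension one and maps onto $V$, so one of its components $E$
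dominates $V$.

At a general point of $E$, both $\tilde\Gamma$ and $E$ are smooth, and $E$
is the only component of $\{\eps=0\}$ through the point. We may therefore
choose analytic coordinates $(t,u_1,\ldots,u_r)$ in which $E=\{t=0\}$ and
$\eps=t^a$ for some $a\geq 1$. Pulling back to $\tilde\Gamma$, we have
$$\dd f_0=t^a\alpha,$$
where $\alpha$ is holomorphic. It follows that $f_0$ is constant on $E$ and
that $\partial f_0/\partial t$ is divisible by $t^a$. Hence $f_0$ is a
constant plus a multiple of $t^{a+1}$, and each
$\partial f_0/\partial u_j$ is divisible by $t^{a+1}$.

The coefficient of each $\dd u_j$ in $\alpha$ is therefore divisible by
$t$. This says that $\alpha$ vanishes on $E$, and so it vanishes on $V$.
\end{proof}

\subsection{Generic perturbations.}
Now take polynomials $g_1,\ldots,g_m\in\C[z]$. For $\eta\in\C^m$, write
$\eta\cdot g=\sum_i\eta_ig_i$ and
$$\Sigma_\eta=\{z\in C\mid (z,-\dd(\eta\cdot g)(z))\in\Lambda\}.$$

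\begin{prop}
\label{prop:finite}
If the map $g=(g_1,\ldots,g_m):C\lra\C^m$ has finite fibres, then
$\Sigma_\eta$ is finite for all $\eta$ in a non-empty Zariski open subset
of $\C^m$.
\end{prop}

\begin{proof}
Consider the closed subvariety
$$\Sigma=\{(z,\eta)\in C\times\C^m\mid z\in\Sigma_\eta\}.$$
It suffices to show that each irreducible component $W$ of $\Sigma$ has
dimension at most $m$.

The map $(z,\eta)\mapsto(z,-\dd(\eta\cdot g)(z))$ takes $W$ into $\Lambda$
and pulls $\alpha$ back to $-\sum_i\eta_i\,\dd g_i$. Applying Lemma
\ref{lem:isotropic} to the closure of the image, we see that
$\sum_i\eta_i\,\dd g_i$ vanishes on $W$.

Let $W'$ be the closure of the image of $W$ under the map
$$(z,\eta)\longmapsto(v,\eta)=(g(z),\eta)\in\C^m\times\C^m.$$
This map has finite fibres, so $\dim W'=\dim W$. The form
$\sum_i\eta_i\,\dd v_i$ vanishes on $W'$, and hence so does its exterior
derivative $\sum_i\dd\eta_i\wedge\dd v_i$. The tangent spaces of $W'$ are
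thus isotropic for a symplectic form on $\C^{2m}$, so $\dim W'\leq m$.
\end{proof}

\section{An isolated critical point implies dominance.}
\label{sec:dominance}

We come to the main step. Here the splitting is arbitrary: it need not
have anything to do with the order of the weights.

\begin{thm}
\label{thm:dominance}
Suppose $f\in\fm^3$ is isolated. Then for every splitting $(y,z)$ of the
variables,
$$J_z(f)\cap k[y]=0.$$
\end{thm}

\subsection{Strategy.}
If $z$ is empty then $J_z(f)=0$, and if $y$ is empty the statement is that
$J(f)$ is a proper ideal. So assume both lists are non-empty. An expression
for an element of $k[y]$ as a member of $J_z(f)$ involves only finitely
many coefficients. The field generated by these and the coefficients of $f$
embeds in $\C$, and being isolated is unaffected by field extension. We may
therefore assume $k=\C$.

We will show that $f(y,\cdot)$ has a critical point whenever $y$ is a small
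multiple of a generic vector. Expand $f$ in powers of $y$:
$$f(y,z)=f_0(z)+\sum_{i=1}^m y_ig_i(z)+R(y,z),
\qquad R\in(y_1,\ldots,y_m)^2.$$
The two hypotheses on $f$ play separate roles. Since $f$ has order at least
three, the first two terms together have a critical point at $z=0$ for
every $y$. Since $f$ is isolated, we will be able to restore the term $R$
without any critical point crossing a suitable sphere.

\subsection{A sphere with no critical points.}
Apply the notation of Section \ref{sec:limits} to $f_0$ and
$g_1,\ldots,g_m$. Setting $y=0$ in the partial derivatives of $f$ gives
$$\Jac(f)/(y_1,\ldots,y_m)\cong\C[z]/(J(f_0),g_1,\ldots,g_m),$$
so the right hand side is finite dimensional. The $g_i$ are homogeneous of
positive weight, by Lemma \ref{lem:weights}. The graded Nakayama lemma
shows that $\C[z]/J(f_0)$ is a finite module over the subalgebra they
generate. Thus $g:C\lra\C^m$ has finite fibres, and Proposition
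\ref{prop:finite} applies.

Fix $\eta$ with $\Sigma_\eta$ finite, and choose $\rho>0$ so that the
sphere $S=\{z\in\C^r\mid \|z\|=\rho\}$ misses $\Sigma_\eta$. For
$\eps\in\C$ and $s\in[0,1]$, put
$$F_{\eps,s}(z)=f_0(z)+\eps\,(\eta\cdot g)(z)+s\,R(\eps\eta,z).$$

\begin{lemma}
\label{lem:sphere}
There is an $\eps_0>0$ such that $F_{\eps,s}$ has no critical point on $S$
whenever $0<|\eps|<\eps_0$ and $s\in[0,1]$.
\end{lemma}

\begin{proof}
Otherwise there are $0\neq\eps_\nu\to 0$, $s_\nu\in[0,1]$ and $z_\nu\in S$
with $\dd F_{\eps_\nu,s_\nu}(z_\nu)=0$. Passing to a subsequence, we may
assume $z_\nu\to z\in S$. The $z$-derivatives of $R(\eps\eta,z)$ are
$O(|\eps|^2)$ uniformly on $S$, so dividing by $\eps_\nu$ gives
$$\frac{\dd f_0(z_\nu)}{\eps_\nu}=-\dd(\eta\cdot g)(z_\nu)+O(|\eps_\nu|)
\lra-\dd(\eta\cdot g)(z).$$
Hence $(z,-\dd(\eta\cdot g)(z))\in\Lambda$. This says that
$z\in\Sigma_\eta$, contrary to the choice of $S$.
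\end{proof}

\subsection{The proof.}
We use the following standard property of the topological degree
\cite[\S 7 and Appendix B]{Milnor}. Let $\Phi:\C^r\lra\C^r$ be a polynomial
map with no zero on $S$. Its zeros inside $S$ form a compact analytic set,
so there are finitely many. Each has positive local degree, and the local
degrees add up to the degree of $\Phi/\|\Phi\|$ on $S$. Thus $\Phi$ has a
zero inside $S$ if and only if this degree is positive.

\begin{proof}[Proof of Theorem \ref{thm:dominance}]
Take $\eta$ as above and $0<|\eps|<\eps_0$. By Lemma \ref{lem:sphere}, the
gradients $\dd F_{\eps,s}$ for $s\in[0,1]$ all have the same degree on $S$.

Since $f\in\fm^3$, the polynomial $f_0$ has order at least three and each
$g_i$ has order at least two. Therefore $\dd F_{\eps,0}$ vanishes at $z=0$,
and the common degree is positive. It follows that
$F_{\eps,1}=f(\eps\eta,\cdot)$ has a critical point $z$ inside $S$. Every
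element of $J_z(f)$ vanishes at $(\eps\eta,z)$.

Now suppose $h\in J_z(f)\cap\C[y]$. We have shown that $h(\eps\eta)=0$ for
infinitely many $\eps$, so $h(\eta)=0$. This holds for all $\eta$ in a
non-empty Zariski open set, so $h=0$.
\end{proof}

\section{Jacobian algebras have no negative derivations.}
\label{sec:proof}

\subsection{The proof of the main theorem.}
The criterion only looks at relations of low weight, so it costs nothing to
allow some further relations.

\begin{thm}
\label{thm:general}
Suppose $f\in\fm^3$ is isolated, and let $\omega_0$ be the smallest weight
of a variable. Let $\fa$ be a homogeneous ideal with
$J(f)\subseteq\fa\subseteq\fm$. Assume that for each weight
$\omega>\omega_0$ of a variable, $\fa$ agrees with $J(f)$ in weights
$<d-\omega$. Then $P/\fa$ has no negative derivations.
\end{thm}

\begin{proof}
By Proposition \ref{prop:criterion}, it suffices to find an ideal adapted
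to each weight $\omega$. If $\omega=\omega_0$ then $y$ is empty, and $\fa$
itself is adapted.

If $\omega>\omega_0$, take $\fb=J_z(f)$ and $c=d-\omega$. We check the
conditions of Definition \ref{defn:adapted}.

(i) The generators $\partial f/\partial z_j$ have weights $\leq c$, whereas
the remaining generators $\partial f/\partial y_i$ of $J(f)$ have weights
$>c$. An element of $\fa$ of weight $<c$ lies in $J(f)$, and hence in
$\fb$.

(ii) The graded ring $P/\fb$ becomes finite dimensional on factoring out
the $m$ homogeneous elements $\partial f/\partial y_i$. By Krull's height
theorem, $\dim P/\fb\leq m$.

(iii) This is Theorem \ref{thm:dominance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:split} we may assume that $f\in\fm^3$. Apply Theorem
\ref{thm:general} with $\fa=J(f)$.
\end{proof}

\subsection{The Hessian quotient.}
Write $\Hess(f)=\det(\partial_i\partial_jf)$. The following algebras are
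the ones considered in \cite{MYZ}.

\begin{cor}
If $f\in\fm^3$ is isolated, then $\Jac(f)/(\Hess(f))$ has no negative
derivations.
\end{cor}

\begin{proof}
The Hessian lies in $\fm$ and is homogeneous of weight
$\sigma=\sum_i(d-2w_i)$. Every term of this sum is positive by Lemma
\ref{lem:weights}. By Theorem \ref{thm:general}, it suffices to show that
$\sigma\geq d-\omega$ for each weight $\omega=w_i>\omega_0$.

If $3\omega\leq d$, then
$$\sigma\geq(d-2\omega)+(d-2\omega_0)>2d-4\omega\geq d-\omega.$$
If $3\omega>d$, the integer $a$ of Lemma \ref{lem:weights} must be $2$, so
there is an index $l$ with $w_l=d-2\omega<\omega$. In particular $l\neq i$,
and
$$\sigma\geq(d-2\omega)+(d-2w_l)=2\omega>d-\omega.\qedhere$$
\end{proof}

\subsection{Nearby complete intersections.}
The conclusion of Theorem \ref{thm:main} survives small deformations of the
relations, whether or not they remain a gradient.

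\begin{cor}
\label{cor:generic}
Suppose the weights $w_1,\ldots,w_n$ admit an isolated polynomial of weight
$d$ over $\C$. Then for $(\phi_1,\ldots,\phi_n)$ in a non-empty Zariski
open subset of $\prod_jP_{d-w_j}$, the algebra
$A=P/(\phi_1,\ldots,\phi_n)$ is a finite dimensional complete intersection
with no negative derivations.
\end{cor}

\begin{proof}
The regular sequences form an open set, on which the Hilbert function of
$A$ is constant. The graded pieces of $A$ therefore form vector bundles
over this set. The derivations of weight $-e$ are the kernel of the map
$$(\partial_i\phi_j):\bigoplus_iA_{w_i-e}\lra\bigoplus_jA_{d-w_j-e},$$
and the source is non-zero for only finitely many $e>0$. Injectivity of
these maps is an open condition, and by Theorem \ref{thm:main} it holds at
$\phi_j=\partial_jf$.
\end{proof}

\section{Halperin's conjecture for Jacobian spaces.}
\label{sec:halperin}

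\subsection{Degeneration of the Serre spectral sequence.}
Call a simply connected space $F$ {\em Jacobian} if there is an isomorphism
of graded algebras $H^*(F;\Q)\otimes\C\cong\Jac(f)$ for some isolated $f$
in variables of even weight. Every such $f$ with rational coefficients
arises in this way, from the elliptic space with Sullivan model
$$(\Lambda(x_1,\ldots,x_n,t_1,\ldots,t_n),\ \dd x_i=0,\ \dd t_i=\partial_if).$$

\begin{thm}
\label{thm:halperin}
Let $F\lra E\lra B$ be a fibration with $B$ path connected and $F$
Jacobian. If $\pi_1(B)$ acts trivially on $H^*(F;\Q)$, the rational Serre
spectral sequence degenerates at $E_2$. In particular,
$H^*(E;\Q)\lra H^*(F;\Q)$ is surjective.
\end{thm}

\begin{proof}
We give the usual argument (compare \cite{Meier}). By Theorem
\ref{thm:main} and extension of scalars, $H^*(F;\Q)$ has no negative
derivations. Suppose inductively that $E_r=H^*(B;\Q)\otimes H^*(F;\Q)$,
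where $r\geq 2$. Choose a basis $\{b_\lambda\}$ of $H^r(B;\Q)$ and write
$$d_r(1\otimes a)=\sum_\lambda b_\lambda\otimes D_\lambda(a).$$
Since $H^*(F;\Q)$ is in even degrees, the Leibniz rule shows that each
$D_\lambda$ is a derivation of weight $1-r<0$, and is therefore zero. As
$d_r$ also vanishes on $H^*(B;\Q)$, it is zero.
\end{proof}

Markl \cite{Markl} showed that the class of spaces satisfying Halperin's
conjecture is closed under fibrations. The conjecture therefore also holds
for all spaces built by iterated fibrations from Jacobian spaces and the
previously known cases.

\subsection{The dual Hurewicz map.}
Take $B$ to be an odd sphere in Theorem \ref{thm:halperin}. Then $E$ is
elliptic, and the conclusion says that the even generators of its minimal
model can be chosen to be cocycles.

Theorem 12.1 of the 2009 preprint \cite{GHS} would give this conclusion for
all elliptic spaces, and so would imply Halperin's conjecture. It does not
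hold in that generality, as the next example shows. We have used an idea
from its proof, but none of the results of \cite{GHS}.

\begin{example}
Consider the minimal Sullivan algebra $\Lambda(x_2,u_3,w_4,a_3,b_5,c_7)$,
where subscripts give degrees, with
$$\dd x=\dd u=0,\quad \dd w=ux,\quad \dd a=x^2,\quad \dd b=xw+ua,\quad
\dd c=w^2+2ub.$$
The associated pure differential kills $(x,w)^2$, so the algebra is
elliptic \cite[Proposition 32.4]{FHT}. In degree four it is spanned by $w$
and $x^2$, and $\dd w\neq 0$. Every cocycle of degree four is therefore
decomposable, and the dual Hurewicz map is not surjective in that degree.
\end{example}

\section{Examples.}
\label{sec:examples}

\subsection{The relative critical locus.}
The first example shows why Theorem \ref{thm:dominance} is about dominance
rather than finiteness.

\begin{example}
Let $f=yz^a+y^bz$ with $b>a\geq 2$, where $y$ has weight $a-1$ and $z$ has
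weight $b-1$. Then $f$ is isolated, and
$$\partial f/\partial z=y\,(az^{a-1}+y^{b-1}).$$
The zero locus contains the whole fibre over $y=0$, so $z$ is not integral
over $k[y]$ modulo $J_z(f)$. The other components dominate the $y$-line,
and $z$ becomes algebraic over $k(y)$.
\end{example}

\begin{example}
Both hypotheses of Theorem \ref{thm:dominance} are needed. The polynomial
$yz$ is isolated but has order two, and $y^2z$ has order three but is not
isolated. In each case $\partial f/\partial z$ is a non-zero element of
$k[y]$.
\end{example}

\subsection{Other algebras.}

\begin{example}
The cohomology of the Grassmannian of $r$-planes in $\C^N$ is the Jacobian
algebra of the power sum $t_1^{N+1}+\cdots+t_r^{N+1}$, written in terms of
the elementary symmetric functions \cite{Gepner}. Theorem
\ref{thm:halperin} thus recovers this case of the theorem of Shiga and
Tezuka \cite{ST} without reference to a Weyl group.
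\end{example}

\begin{example}
\label{eg:notgradient}
Give $y$ weight $1$ and $z$ weight $2$. The algebra $k[y,z]/(y,z)^2$ has
the negative derivation $y\,\partial/\partial z$, so some hypothesis on the
relations is essential.

The complete intersection $k[y,z]/(y^2,z^2)$ has no negative derivations,
but Proposition \ref{prop:criterion} does not detect this. An ideal
satisfying conditions (i) and (ii) of Definition \ref{defn:adapted} for
$\omega=2$ must contain $y^2$, so it fails (iii). For a Jacobian algebra
the relations of lowest weight belong to the variables of highest weight,
and Theorem \ref{thm:dominance} excludes this behaviour. A proof of
Halperin's conjecture in general would have to accommodate it.
\end{example}

\begin{thebibliography}{99}

\bibitem{Chen} H.Chen
``On negative weight derivations of the moduli algebras of weighted
homogeneous hypersurface singularities.''
Math. Ann. {\bf 303} (1995), 95--107.

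\bibitem{CXY} H.Chen, Y.-J.Xu and S.S.-T.Yau
``Nonexistence of negative weight derivation of moduli algebras of weighted
homogeneous singularities.''
J. Algebra {\bf 172} (1995), 243--254.

\bibitem{CYZ} H.Chen, S.S.-T.Yau and H.Zuo
``Non-existence of negative weight derivations on positively graded
Artinian algebras.''
Trans. Amer. Math. Soc. {\bf 372} (2019), 2493--2535.

\bibitem{Das} D.Das
``On solvability of automorphism groups of commutative algebras.''
Preprint, arXiv:2512.24364.

\bibitem{FHT} Y.F\'elix, S.Halperin and J.-C.Thomas
``Rational homotopy theory.''
Graduate Texts in Mathematics {\bf 205}, Springer-Verlag (2001).

\bibitem{Gepner} D.Gepner
``Fusion rings and geometry.''
Comm. Math. Phys. {\bf 141} (1991), 381--411.

\bibitem{GHS} J.P.C.Greenlees, K.Hess and S.Shamir
``Complete intersections in rational homotopy theory.''
Preprint, arXiv (June 2009). References are to this version.

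\bibitem{Hironaka} H.Hironaka
``Stratification and flatness.''
Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff (1977),
199--265.

\bibitem{KW} L.Kennard and Y.Wu
``Halperin's conjecture in formal dimensions up to 20.''
Comm. Algebra {\bf 51} (2023).

\bibitem{Lupton} G.Lupton
``Note on a conjecture of Stephen Halperin's.''
Lecture Notes in Math. {\bf 1440}, Springer-Verlag (1990), 148--163.

\bibitem{MYZ} G.Ma, S.S.-T.Yau and H.Zuo
``On the non-existence of negative weight derivations of the new moduli
algebras of singularities.''
J. Algebra {\bf 564} (2020), 199--246.

\bibitem{Markl} M.Markl
``Towards one conjecture on collapsing of the Serre spectral sequence.''
Rend. Circ. Mat. Palermo (2) Suppl. {\bf 22} (1990), 151--159.

\bibitem{Meier} W.Meier
``Rational universal fibrations and flag manifolds.''
Math. Ann. {\bf 258} (1982), 329--340.

\bibitem{Milnor} J.Milnor
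``Singular points of complex hypersurfaces.''
Annals of Mathematics Studies {\bf 61}, Princeton University Press (1968).

\bibitem{Sabbah} C.Sabbah
``Quelques remarques sur la g\'eom\'etrie des espaces conormaux.''
Ast\'erisque {\bf 130} (1985), 161--192.

\bibitem{ST} H.Shiga and M.Tezuka
``Rational fibrations, homogeneous spaces with positive Euler
characteristics and Jacobians.''
Ann. Inst. Fourier {\bf 37} (1987), 81--106.

\bibitem{XY} Y.-J.Xu and S.S.-T.Yau
``Micro-local characterization of quasi-homogeneous singularities.''
Amer. J. Math. {\bf 118} (1996), 389--399.

\bibitem{YZ} S.S.-T.Yau and H.Zuo
``Derivations of the moduli algebras of weighted homogeneous hypersurface
singularities.''
J. Algebra {\bf 457} (2016), 18--25.

\end{thebibliography}
\end{document}
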